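\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[text={6in,8.5in},centering]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[Inverse problems with several wave speeds]{Gel'fand and fractional Calder\'on problems for systems with several wave speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that waves generated and recorded in an arbitrary open subset of a three-dimensional elastic body determine its density and all 21 components of its stiffness tensor. This holds in a class of smooth media that contains every isotropic medium and is residual among anisotropic ones. Nothing is assumed about the rays. The same method determines a closed manifold together with an elliptic system having up to three wave speeds, and it solves the fractional Calder\'on problem with a potential for such systems. The proof applies unique continuation, on the product of the two media, to the kernel of a unitary operator that intertwines them.
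\end{abstract}

\maketitle

\section{Introduction}

Waves that are produced and recorded in a small open set determine a closed Riemannian manifold. This solution of Gel'fand's inverse problem is also what recovers the geometry in the fractional Calder\'on problem, most recently in the theorem of Feizmohammadi, Krupchyk and Uhlmann \cite{FKU} on the joint determination of a metric and a potential. It applies to equations in which all waves travel at the same speed. The equations of elasticity, on which seismic imaging is based, have two speeds in an isotropic medium and three in an anisotropic one. In this paper we prove uniqueness for such systems. The observation set is arbitrary, and conjugate points and trapped rays are allowed.

The single-speed theory rests on the boundary control method \cite{Be,BK}. Its key fact is that the waves sent from a set during time $t$ are dense among the functions supported within distance $t$ of that set. With several speeds, the waves spread at the largest speed, but they are dense only in the region reached at the smallest. We close this gap by an argument that works only in dimensions two and higher.

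We first fix the setting. Let $M$ be a connected smooth manifold without boundary, of dimension $n\geq2$, with a smooth positive density. Let $E$ be a real vector bundle over $M$ with a fibre metric. A \emph{system} is a nonnegative self-adjoint operator $A$ on $L^2(M;E)$ that acts on $C_0^\infty$ as a second order differential operator with smooth coefficients, and whose principal symbol $a(x,\xi)$ is positive definite for $\xi\neq0$. For a nonempty open set $O\subset M$, put
\[
T(A,O)=\inf_g\,\sup_{x\in M}\dist_g(x,O),
\]
where $g$ runs over the Riemannian metrics with $a(x,\xi)\geq|\xi|_g^2I$.

The main example is an elastic body. Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary. A \emph{medium} is a pair $(\rho,c)$, smooth on $\overline\Omega$, where $\rho>0$ and where the tensor $c_{ijkl}=c_{jikl}=c_{klij}$ is positive definite on symmetric matrices. The set $\mathcal M$ of all media is a Baire space in the $C^\infty$ topology. A medium is isotropic if $c_{ijkl}=\lambda\delta_{ij}\delta_{kl}+\mu(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk})$. Each medium defines the system
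\[
(Au)_i=-\rho^{-1}\sum_{j,k,l}\partial_j(c_{ijkl}\partial_lu_k)
\quad\text{on }L^2(\Omega,\rho\,dx;\R^3),
\]
with the traction-free boundary condition. In the isotropic case, $T(A,O)$ is the time that shear waves from $O$ need to fill $\Omega$. For a force $F\in C_0^\infty((0,T)\times O;\R^3)$, let $u$ solve $\rho(\partial_t^2+A)u=F$ with zero initial data, and set
\[
\Lambda^{O,T}_{\rho,c}F=u|_{(0,T)\times O}.
\]

Our main result is as follows.

\begin{theorem}\label{thm:elastic}
There is a set $\mathcal A\subset\mathcal M$ that contains every isotropic medium, is residual in $\mathcal M$, and has the following property. Let $(\rho_j,c_j)\in\mathcal A$, $j=1,2$, let $O\subset\Omega$ be a nonempty open set, and let $T>2\max_jT(A_j,O)$. If
\[
\Lambda^{O,T}_{\rho_1,c_1}=\Lambda^{O,T}_{\rho_2,c_2},
\]
then $\rho_1=\rho_2$ and $c_1=c_2$ in $\Omega$.
\end{theorem}

The set $\mathcal A$ is described by two notions that make sense for any system. The first is unique continuation across noncharacteristic hypersurfaces. We say that $A$ has the \emph{Holmgren property} if the following holds.
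\begin{itemize}
\item[(H)] Let $u$ be a smooth solution of $(\partial_t^2+A)u=0$ in an open subset of $\R\times M$, and let $\phi$ be a smooth real function. If $\phi|_{\supp u}$ has a local maximum at $(t,x)$, then $(\partial_t\phi)^2\in\spec a(x,d_x\phi)$ there.
\end{itemize}
The second concerns only the symbol. We call $p\in M$ a \emph{regular point} of $A$ if the following two conditions hold.
\begin{itemize}
\item[(R1)] There is $\ell\leq3$ such that $a(x,\xi)$ has at most $\ell$ distinct eigenvalues for all $x$ near $p$ and all $\xi$, and the set of $\xi$ for which $a(p,\xi)$ has fewer than $\ell$ distinct eigenvalues has dimension at most $n-2$.
\item[(R2)] If $m(\xi)$ is a symmetric endomorphism of $E_p$ that depends linearly on $\xi$ and commutes with $a(p,\xi)$ for every $\xi$, then each $m(\xi)$ is a multiple of the identity.
\end{itemize}
Condition (R1) allows isolated acoustic axes in dimension three. Condition (R2) expresses that the modes are coupled. The set $\mathcal A$ consists of the media that satisfy (H) and are regular on a connected dense open subset of $\Omega$.

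For general systems, the manifold and the bundle are recovered as well. When we say that $O$ is a common open set, we mean that the densities, bundles and fibre metrics are also identified over $O$.

\begin{theorem}\label{thm:system}
Let $A_j$, $j=1,2$, be systems with the Holmgren property on bundles $E_j$ over closed connected manifolds $M_j$. Assume that every point of $M_1$ is regular for $A_1$. Let $O$ be a common nonempty open set and let $T>2\max_jT(A_j,O)$. Suppose that
\begin{equation}\label{eq:data}
\cos(t\sqrt{A_1})f=\cos(t\sqrt{A_2})f\quad\text{on }O,
\qquad 0\leq t<T,\quad f\in C_0^\infty(O).
\end{equation}
Then there are a diffeomorphism $\Phi:M_1\to M_2$ and a bundle isomorphism $G:E_1\to E_2$ covering it, both equal to the identity over $O$, such that $Uv=(Gv)\circ\Phi^{-1}$ is unitary and $UA_1=A_2U$.
\end{theorem}

The hypotheses hold for isotropic elasticity on every closed Riemannian manifold, with arbitrary smooth coefficients $\rho>0$, $\mu>0$, $\lambda>-2\mu/n$; see Lemma~\ref{lem:iso}. Combining Theorem~\ref{thm:system} with the reduction found in \cite{FKU}, we obtain its nonlocal counterpart.

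\begin{theorem}\label{thm:frac}
Let $M_j$, $E_j$, $A_j$ and $O$ be as in Theorem~\ref{thm:system}, without assuming \eqref{eq:data}. Let $\alpha\in(0,1)$, and let $V_j$ be smooth symmetric endomorphisms of $E_j$ such that $P_j=A_j^\alpha+V_j$ is invertible. Suppose that $A_1=A_2$ and $V_1=V_2$ over $O$, and that
\[
(P_1^{-1}f)|_O=(P_2^{-1}f)|_O,\qquad f\in C_0^\infty(O).
\]
Then the conclusion of Theorem~\ref{thm:system} holds, and $UV_1=V_2U$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:elastic} settles the boundary problem of isotropic elastodynamics. Suppose that two smooth isotropic media have the same Dirichlet-to-Neumann map on $(0,T)\times\partial\Omega$, where $T$ exceeds twice the largest shear travel time to the boundary in each. By \cite{Ra1}, their coefficients agree to infinite order on $\partial\Omega$. They therefore extend to isotropic media on a ball $\widetilde\Omega\supset\overline\Omega$ that coincide on $O=\widetilde\Omega\setminus\overline\Omega$. Take a wave of the first medium with force in $O$, and replace it in $\Omega$ by the wave of the second medium with the same boundary values. The tractions match, so the result is the wave of the second medium with the same force. Hence the maps $\Lambda^{O,T}$ agree, and so do $\rho$, $\lambda$ and $\mu$.
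\end{remark}

\begin{remark}
A condition such as (R2) is needed in Theorem~\ref{thm:system}. If $A$ is the direct sum of two scalar operators with different speeds, one summand can be moved by a diffeomorphism fixing $O$ while the other is kept in place, and the data do not change.
\end{remark}

\begin{remark}
We do not prove uniqueness among all smooth anisotropic media. The proof uses (H) for both media, as the boundary control method does, and in the anisotropic case we establish (H) only generically. We also do not treat boundary determination for anisotropic media, or systems with more than three speeds.
\end{remark}

\subsection{Previous literature}

The boundary control method was introduced by Belishev \cite{Be} and extended to manifolds by Belishev and Kurylev \cite{BK}. For smooth coefficients it depends on Tataru's theorem \cite{Ta}, which is (H) for scalar operators. See \cite{KKL} for an account and \cite{HLOS} for interior observation sets. The method has been adapted to systems with one speed: Maxwell's equations with polarization independent velocity \cite{KLS}, Dirac operators \cite{KL}, and connection Laplacians \cite{KOP}. Two-speed systems in one dimension were studied in \cite{BBI}, and controllability for the Lam\'e system in \cite{BL}.

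Uniqueness results for smooth elastic media in the time domain have instead passed through travel times and ray transforms, and so require conditions on the rays. In the isotropic case, the two speeds were recovered in \cite{Ra2} under simplicity assumptions and in \cite{SUV} under a convex foliation condition; see \cite{Bh} for the density. Anisotropic results cover special transversely isotropic media \cite{MR}, piecewise analytic media with symmetries \cite{dHNZ}, and piecewise constant media \cite{CNO}. The pointwise recovery of a generic stiffness tensor from its slowness surface is studied in \cite{dHILV}.

Two recent preprints concern static problems. The smooth anisotropic Calder\'on problem is treated in \cite{OA1}. In \cite{OA2}, the two Lam\'e moduli of an isotropic body are recovered from full static boundary data, which do not involve the density. Neither result is used here. To our knowledge, Theorem~\ref{thm:elastic} is the first global uniqueness theorem for smooth, fully anisotropic elastic media.

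The fractional Calder\'on problem originates in \cite{GSU}. Its geometric version was solved in \cite{FGKU} by a reduction to the wave equation, and the potential was added, with no geometric restriction, in \cite{FKU}. The versions for systems in \cite{Ch,QU} have one speed. The reduction in our proof of Theorem~\ref{thm:frac} is the one of \cite{FGKU,FKU}. The new ingredient is Theorem~\ref{thm:system}.

\subsection{Outline of the proof}

Equality of the data gives a unitary operator $U$ with $UA_1=A_2U$ that is the identity on $O$. This step is standard and rests on Blagoveshchenskii's identity; see \cite{KKL}. We must show that $U$ comes from a map of points. The plan of identifying an intertwining operator with a point map appears, under a positivity hypothesis, in \cite{Ar}. As we understand it, a transfer of solutions between two media is also central to \cite{OA1}.

Suppose that $U$ is known to be the identity on a half-space $\{x_n<0\}$, near the origin. We study the support $R$ of its kernel $U(x,y)$. The usual domain of influence arguments give only $|x-y|\leq Cx_n$ on the part of $R$ where $x_n>0$. Our starting point is that every exterior normal $(\xi,\eta)$ of $R$ is such that $a_2(x,\xi)$ and $a_1(y,\eta)$ share an eigenvalue. Exterior normals of supports are a classical tool \cite[Section~8.5]{Ho}, and we handle them by the penalization arguments of viscosity theory \cite{CIL}.

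We use this property twice. First, a blow-up argument improves the bound to $|x-y|=o(x_n)$. A wider support would pair waves of different speeds, and such a pairing cannot be continued from incoming to outgoing directions through the tangential ones. Second, a barrier argument shows that the width $\delta$ of $R$ in a thin lens is at most the size $\eps$ of $a_1-a_2$ there.

In the other direction, a bounded operator of width $\delta$ differs from a first order differential operator by $O(\delta^2)$. By (R2), the first order part can be absorbed into a change of coordinates. This gives $\eps\leq C\delta^{3/2}$ in a slightly thinner lens. Iterating the two estimates yields $\delta=0$ near the origin.

Section~\ref{sec:prelim} constructs $U$ and proves the property of its support. Section~\ref{sec:local} contains the local argument just described. Section~\ref{sec:proofs} proves the three theorems.

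\section{Preliminaries}\label{sec:prelim}

We write $\cC_j(t)=\cos(t\sqrt{A_j})$. The letter $C$ denotes constants that may change from line to line. A section that lies in the domain of every power of a system is smooth, by elliptic regularity.

\subsection{Consequences of the Holmgren property}

\begin{lemma}\label{lem:cones}
Let $A$ satisfy \textup{(H)}, and let $u$ be a smooth solution of $(\partial_t^2+A)u=0$.

\textup{(i)} Let $u$ be defined on $\R\times B(z,r)$, where $B(z,r)$ is a coordinate ball in which $a(x,\xi)<c^2|\xi|^2I$ for $\xi\ne0$. If $u=\partial_tu=0$ at $t=0$, then $u=0$ where $c|t|+|x-z|<r$.

\textup{(ii)} Let $u$ be defined on $\R\times M$, and let $a(x,\xi)\geq|\xi|_g^2I$. If $u$ vanishes near $[-T,T]\times\{z\}$, then $u=0$ where $|t|+\dist_g(x,z)<T$.
\end{lemma}

\begin{proof}
(i) By symmetry it suffices to consider $t\geq0$. Replacing $u$ by zero for $t<0$ gives another smooth solution. Let $\phi=-ct-(|x-z|^2+\eps^2)^{1/2}$. If $\phi>-r$ somewhere on the support of this solution, then $\phi$ attains a maximum on that support. This contradicts (H), since $(\partial_t\phi)^2I>a(x,d_x\phi)$. Now let $\eps\to0$.

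(ii) Suppose first that $x_0$ lies in a normal ball about $z$, that $|t_0|+\dist_g(x_0,z)<T$, and that $(t_0,x_0)\in\supp u$. Let
\[
\phi=-\dist_g(x,z)-\kappa\bigl((t-t_0)^2+\eps^2\bigr)^{1/2}.
\]
For $\kappa<1$ close to $1$ and small $\eps$, the set $\{\phi\geq\phi(t_0,x_0)\}$ is a compact subset of the product of $(-T,T)$ and the normal ball. So $\phi$ attains its maximum on $\supp u$ at a point with $x\neq z$. There $(\partial_t\phi)^2<1$ and $a(x,d_x\phi)\geq I$, contradicting (H). The general case follows by repeating this step along a path from $z$ of almost minimal length.
\end{proof}

The next observation lets us pass to the limit in statements like (H).

\begin{lemma}\label{lem:limit}
Let $Z$ and $Z_k$ be closed subsets of an open set in Euclidean space. Suppose that $z_0$ is a limit of points $z_k\in Z_k$, and that every cluster point of a sequence with $k$th term in $Z_k$ lies in $Z$. If $\phi$ is continuous and $\phi|_Z$ has a local maximum at $z_0$, then for large $k$ the restriction of $\phi-|z-z_0|^2$ to $Z_k$ has a local maximum at a point that tends to $z_0$.
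\end{lemma}

\begin{proof}
Maximize over the part of $Z_k$ in a small closed ball about $z_0$. A cluster point $z$ of the maximizers lies in $Z$ and satisfies $\phi(z)-|z-z_0|^2\geq\phi(z_0)$. Hence $z=z_0$.
\end{proof}

\subsection{From local data to an intertwining operator}

\begin{lemma}\label{lem:unitary}
Let $A_1,A_2$ be systems satisfying \textup{(H)}, and assume \eqref{eq:data} with $T>2\max_jT(A_j,O)$. Then there is a unitary operator $U:L^2(M_1;E_1)\to L^2(M_2;E_2)$ such that $UA_1=A_2U$ and $Uf=f$ for $f\in C_0^\infty(O)$.
\end{lemma}

\begin{proof}
Choose $\max_jT(A_j,O)<T_0<T_1<T/2$. We claim that the sections $\cC_j(t)f$, with $|t|\leq T_0$ and $f\in C_0^\infty(O)$, span a dense subspace. If $v$ is orthogonal to them, then $\cC_j(t)v=0$ on $O$ for $|t|\leq T_0$. Mollifying in $t$ gives smooth solutions, which vanish at $t=0$ by Lemma~\ref{lem:cones}(ii). Hence $v=0$.

The identity $2\cC_j(s)\cC_j(t)=\cC_j(t+s)+\cC_j(t-s)$ and \eqref{eq:data} show that the assignment $\cC_1(t)f\mapsto\cC_2(t)f$, $|t|\leq T_1$, preserves inner products. It therefore extends to a unitary operator $U$. The same identity, used for $|t|\leq T_0$, gives $U\cC_1(s)=\cC_2(s)U$ for $|s|\leq T_1-T_0$. Differentiating twice at $s=0$ gives $UA_1=A_2U$.
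\end{proof}

\subsection{The support of an intertwining operator}

Until the end of Section~\ref{sec:local}, $A_1$ and $A_2$ are systems satisfying (H), and $U$ is a unitary operator with $UA_1=A_2U$. In particular, $U$ and $U^{-1}$ map $C_0^\infty$ into $C^\infty$. We write $x$ for points of $M_2$ and $y$ for points of $M_1$. Let $R\subset M_2\times M_1$ be the support of the Schwartz kernel of $U$. Let $S\subset\R\times M_2\times M_1$ be the support of the kernel of
\[
W(t)=\cC_2(t)U=U\cC_1(t).
\]

\begin{proposition}\label{prop:normal}
\textup{(i)} We have $S\cap\{t=0\}=\{0\}\times R$. Moreover, if $(t,x,y)\in S$, with $x$ in a fixed compact subset of a chart and $|t|$ small, then there is $(\tilde x,y)\in R$ with $|x-\tilde x|\leq C|t|$.

\textup{(ii)} If $\phi$ is smooth and $\phi|_S$ has a local maximum at $(t,x,y)$, then at this point
\[
(\partial_t\phi)^2\in\spec a_2(x,d_x\phi)\cap\spec a_1(y,d_y\phi).
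\]

\textup{(iii)} If $\phi$ is smooth and $\phi|_R$ has a local maximum at $(x,y)$, then $a_2(x,d_x\phi)$ and $a_1(y,d_y\phi)$ have a common eigenvalue.
\end{proposition}

\begin{proof}
(i) Since $W$ is strongly continuous and $W(0)=U$, we have $\{0\}\times R\subset S$. Let $c$ be as in Lemma~\ref{lem:cones}(i), and suppose that there is no $(\tilde x,y)\in R$ with $|x-\tilde x|\leq c|t|$. Then there is $r>c|t|$ such that $Uf=0$ on $B(x,r)$ for all smooth $f$ supported near $y$. By that lemma, the kernel of $W$ vanishes near $(t,x,y)$. This proves the second assertion, and the case $t=0$ completes the first.

(ii) Let $W_k$ be mollifications of $W$ in $t$, at scales tending to zero. Their kernels are smooth. For fixed $y$, their columns solve $(\partial_t^2+A_2)u=0$. Since $W_k\to W$, after passing to a subsequence there are points $(t_k,x_k,y_k)\to(t,x,y)$ at which some column $u_k$ of $W_k(\cdot,\cdot,y_k)$ is nonzero. Apply Lemma~\ref{lem:limit} with $Z=S$ and $Z_k=\supp u_k\times\{y_k\}$, apply (H) to $u_k$, and let $k\to\infty$. This gives $(\partial_t\phi)^2\in\spec a_2(x,d_x\phi)$. The same argument for the adjoint of $W$ gives the other inclusion.

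(iii) Write $z_0=(x,y)$, and maximize $\phi(z)-|z-z_0|^2-kt^2$ over the part of $S$ in a small compact neighbourhood of $(0,z_0)$. The maximum is at least $\phi(z_0)$. So, as $k\to\infty$, every cluster point of the maximizers has $t=0$, lies in $\{0\}\times R$ by (i), and hence equals $(0,z_0)$. By (ii), the two symbols share an eigenvalue at the maximizers. This property passes to the limit.
\end{proof}

\section{Locality of the intertwining operator}\label{sec:local}

We say that $U$ is \emph{local} on an open set $D\subset M_1$ if there are a diffeomorphism $\Phi$ of $D$ onto an open subset of $M_2$, and a bundle isomorphism $G$ covering it, such that $Uf=(Gf)\circ\Phi^{-1}$ for $f\in C_0^\infty(D)$. Then $U$ maps $L^2(D)$ onto $L^2(\Phi(D))$, and unitarity gives
\begin{equation}\label{eq:local}
(Uv)(\Phi(y))=G(y)v(y)\quad\text{on }D,\qquad v\in L^2(M_1;E_1).
\end{equation}
This section proves the following continuation principle, one step in each subsection.

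\begin{proposition}\label{prop:local}
Let $p\in M_1$ be a regular point of $A_1$, and let $q\in M_2$. Suppose that there are coordinates centred at $p$ and $q$, and frames near these points, in which $Uf=f$ for all $f\in C_0^\infty(B^-)$, where $B^-=\{|y|<r_0,\ y_n<0\}$. Then $U$ is local on a neighbourhood of $p$.
\end{proposition}

We work in these coordinates and write $x=(x',x_n)$ and $x_n^+=\max(x_n,0)$. By \eqref{eq:local}, $Uv=v$ on $B^-$ for all $v$. Also $A_1=A_2$ on $B^-$.

\subsection{A first bound on the support, and a normalization}

\begin{lemma}\label{lem:coarse}
If $(x,y)\in R$ and one of $x,y$ is close to $0$, then so is the other, and
\[
|x-y|\leq C\min(x_n^+,y_n^+).
\]
\end{lemma}

\begin{proof}
Let $z\in B^-$ be close to $0$, let $r$ be small, and let $v\in C_0^\infty(M_2;E_2)$ vanish on $B(z,r)$. By Lemma~\ref{lem:cones}(i), $\cC_2(t)v$ vanishes near $(-r/c,r/c)\times\{z\}$. On $B^-$ it coincides with $\cC_1(t)U^{-1}v$. By Lemma~\ref{lem:cones}(ii), $U^{-1}v=0$ on $B(z,r/C)$. Thus $(x,y)\in R$ and $|y-z|<r/C$ imply $|x-z|\leq r$.

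Letting $z$ tend to the point of $\{y_n\leq0\}$ nearest to $y$, we get $|x-y|\leq Cy_n^+$. The other bound follows by exchanging the two systems.
\end{proof}

By this lemma, the values of $Uv$ near $0$ depend only on the values of $v$ near $0$. We may therefore apply $U$ to polynomials, and to matrices column by column. Let $N$ be the rank of the bundles. We make three changes, each of which preserves the hypothesis of Proposition~\ref{prop:local} after $r_0$ is decreased.

First, we change both frames by the same matrix function, so that the inner product on $M_1$ becomes $(u,v)=\int u\cdot v\,dy$ near $0$. Then $a_1$ is a symmetric matrix. Second, we take the columns of $U(I)$ as the new frame on $M_2$. Third, we take the functions $N^{-1}\tr U(y_kI)$ as the new coordinates on $M_2$. The last two changes are the identity on $B^-$, so they are invertible near $0$. We now have
\begin{equation}\label{eq:gauge}
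U(I)=I,\qquad U(y_kI)=x_kI+m_k(x),\qquad\tr m_k=0,
\end{equation}
with smooth matrices $m_k$. The inner product on $M_2$ is $(Qu,v)$ for a smooth positive symmetric matrix $Q(x)$. On $B^-$ we have $m_k=0$ and $Q=I$.

\subsection{Excluding conversion between different speeds}

\begin{lemma}\label{lem:narrow}
As $(x,y)\to(0,0)$ in $R$ with $y_n>0$, we have $|x-y|/y_n\to0$.
\end{lemma}

\begin{proof}
Write $a(\xi)=a_1(0,\xi)=a_2(0,\xi)$.

\emph{Step 1: the limit set.} Let $\Sigma\subset\R\times\R^n$ be the set of all limits
\[
(t,w)=\lim_{k\to\infty}\frac{(t^k,\,x^k-y^k)}{y^k_n},
\qquad S\ni(t^k,x^k,y^k)\to0,\quad y_n^k>0.
\]
It is closed and invariant under $t\mapsto-t$. By Proposition~\ref{prop:normal}(i) and Lemma~\ref{lem:coarse}, we have $|w|\leq C(1+|t|)$ on $\Sigma$, and the slice $K=\{w:(0,w)\in\Sigma\}$ consists of the limits formed with points of $R$. Since $U$ is injective, $K$ is nonempty. Lemma~\ref{lem:coarse} also gives $x_n\geq y_n/C$ when $y_n>0$, so
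\begin{equation}\label{eq:K}
1+w_n\geq1/C\quad\text{on }K.
\end{equation}
We have to show that $K=\{0\}$.

Put $h(t,\xi)=\sup\{\xi\cdot w:(t,w)\in\Sigma\}$. This function is even and upper semicontinuous in $t$. We claim that if $\psi$ is smooth and $h(\cdot,\xi)-\psi$ has a finite local maximum at $t_0$, then $\tau=\psi'(t_0)$ satisfies
\begin{equation}\label{eq:slope}
\tau^2\in\spec a(\xi)\cap\spec a(\xi+\beta e_n),
\qquad\beta=h(t_0,\xi)-\tau t_0.
\end{equation}

To see this, choose $w$ attaining $h(t_0,\xi)$, and a sequence $(t^k,x^k,y^k)$ that produces $(t_0,w)$. Let $Z_k$ be obtained from $S$ by subtracting $((y^k)',0)$ from $x$ and $y$, and then dividing all variables by $y_n^k$. In the region $y_n>0$, the cluster points of the sets $Z_k$ lie in $Z=\{(t,x,y):(t,x-y)/y_n\in\Sigma\}$. The point $z_0=(t_0,e_n+w,e_n)$ is a limit of points of $Z_k$. On $Z$, the function
\[
\xi\cdot(x-y)/y_n-\psi(t/y_n)
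\]
has a local maximum at $z_0$, where its differential is $(-\tau,\xi,-\xi-\beta e_n)$. Lemma~\ref{lem:limit} and Proposition~\ref{prop:normal}(ii) now give \eqref{eq:slope}.

\emph{Step 2: dependence on time.} The function $h(\cdot,\xi)$ is convex. Otherwise some affine function would dominate it at the ends of an interval but not inside. Tilting this affine function slightly, we would obtain \eqref{eq:slope} for an interval of values of $\tau$, which is impossible. Since $h(0,\xi)$ is finite, the same comparison shows that $h(\cdot,\xi)$ is finite everywhere.

At each point where it is twice differentiable, a convex function is touched from above by a parabola. So $\partial_th$ takes values in a finite set almost everywhere. Thus, for $t\geq0$, the graph of $h(\cdot,\xi)$ consists of finitely many affine pieces $\tau t+\beta$. Their slopes are nonnegative and increasing, their intercepts are decreasing, and each pair $(\tau,\beta)$ satisfies \eqref{eq:slope}. We also record that
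\begin{equation}\label{eq:lip}
|h(t,\xi)-h(t,\tilde\xi)|\leq C(1+|t|)|\xi-\tilde\xi|.
\end{equation}

By (R1), there is a dense set of $\xi'\in\R^{n-1}\setminus\{0\}$ such that $a(\xi',s)$ has exactly $\ell$ distinct eigenvalues for every $s\in\R$. This is where $n\geq2$ is needed. Fix such a $\xi'$, and call the eigenvalues $\sigma_1(s)<\dots<\sigma_\ell(s)$. They are continuous and tend to infinity with $|s|$. Hence
\begin{equation}\label{eq:min}
\min\sigma_1<\dots<\min\sigma_\ell.
\end{equation}
They are strictly increasing for large $s$, where $\partial_sa(\xi',s)$ is positive definite. The largest one is strictly convex, being a maximum of uniformly convex quadratic polynomials. Set
\[
F(s)=s+h(0,(\xi',s))=\max_{w\in K}\bigl(\xi'\cdot w'+(1+w_n)s\bigr).
\]
By \eqref{eq:K}, $F(s)\to\pm\infty$ as $s\to\pm\infty$.

\emph{Step 3: the fastest wave.} We claim that
\begin{equation}\label{eq:notfast}
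F(s)>s\quad\Longrightarrow\quad
\sigma_i(s)=\sigma_k(F(s))\ \text{ for some }i<\ell\text{ and some }k.
\end{equation}
By \eqref{eq:slope}, it suffices to show that the first affine piece of $h(\cdot,(\xi',s))$ does not have slope $\sqrt{\sigma_\ell(s)}$ when $F(s)>s$.

The slope of the last piece is continuous in $s$, by \eqref{eq:lip}. So it equals $\sqrt{\sigma_i(s)}$ for an index $i$ independent of $s$. If $i<\ell$, there is nothing more to prove. Suppose that $i=\ell$. Let $\beta(s)$ be the intercept of the last piece, and put $F_*(s)=s+\beta(s)\leq F(s)$. It is enough to prove that $F_*(s)\leq s$ for all $s$.

By \eqref{eq:slope}, we have $\sigma_\ell(s)=\sigma_k(F_*(s))$ for some $k$, so $F_*$ is locally bounded. If there is more than one piece, the last one begins no later than at
\[
t=\frac{F(s)-F_*(s)}{\sqrt{\sigma_\ell(s)}-\sqrt{\sigma_{\ell-1}(s)}},
\]
and this is locally bounded too. Hence, locally in $s$, we have $\beta(s)=h(t,(\xi',s))-t\sqrt{\sigma_\ell(s)}$ for one fixed large $t$. So $F_*$ is continuous, and therefore $k$ is independent of $s$.

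Suppose that $k<\ell$. Then $F_*(s)-s$ never vanishes. If it were positive, the inequalities $s<F_*\leq F$ would make $F_*$ surjective. This would give $\min\sigma_\ell=\min\sigma_k$, contrary to \eqref{eq:min}. Hence $F_*(s)<s$.

Suppose that $k=\ell$, and let $s_0$ be the minimum point of $\sigma_\ell$. Then $F_*(s)=s_0$ only for $s=s_0$. Since $F_*(s)\to-\infty$ as $s\to-\infty$, we have $F_*(s)<s_0$ for $s<s_0$. Strict convexity now gives $F_*(s)=s$ for $s<s_0$, and $F_*(s)\leq s$ for $s\geq s_0$. This proves \eqref{eq:notfast}.

\emph{Step 4: the slower waves.} We show that $i>k$ cannot occur in \eqref{eq:notfast}. Since $\ell\leq3$, it would require $\ell=3$ and $(i,k)=(2,1)$. Let $J$ be a component of $\{s:F(s)>s\}$, and let $J_{ik}$ be the subset of $J$ where $\sigma_i(s)=\sigma_k(F(s))$. The sets $J_{ik}$ with $i\leq2$ are closed in $J$ and cover it. On $J_{21}$ we have
\[
\sigma_1(s)<\sigma_2(s)=\sigma_1(F(s))<\sigma_2(F(s)),
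\]
so $J_{21}$ meets none of the others. If it is nonempty, it therefore equals $J$. At a finite endpoint of $J$ we would have $F(s)=s$, and hence $\sigma_2(s)=\sigma_1(s)$. So $J=\R$, and $\min\sigma_2=\min\sigma_1$ because $F$ is surjective. This contradicts \eqref{eq:min}.

Thus $i\leq k$ in \eqref{eq:notfast}. For large $s$ this is incompatible with the strict monotonicity of the eigenvalues. We conclude that
\begin{equation}\label{eq:large}
h(0,(\xi',s))\leq0\quad\text{for all large }s.
\end{equation}
In particular $w_n\leq0$ on $K$, that is, $\limsup x_n/y_n\leq1$. The argument has used (R1) only for the common symbol $a$, so we may exchange the two systems. It follows that $w_n=0$ on $K$. Now \eqref{eq:large} says that $\xi'\cdot w'\leq0$ on $K$ for a dense set of $\xi'$. Hence $K=\{0\}$.
\end{proof}

\subsection{From the symbols to the support}

Let $\theta(z)=z_n+|z'|^2$. For small $d\geq0$, consider the compact lens $X_d=\{z_n\geq0,\ \theta(z)\leq d\}$, and define
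\begin{align*}
\delta(d)&=\max\{|x-y|:(x,y)\in R,\ x\in X_d\text{ or }y\in X_d\},\\
\eps(d)&=\max\{\|a_1(z,\xi)-a_2(z,\xi)\|:z\in X_d,\ |\xi|=1\}.
\end{align*}
Both functions are nondecreasing and right-continuous. By Lemmas~\ref{lem:coarse} and~\ref{lem:narrow}, $\delta(d)=o(d)$. Since $a_1=a_2$ on $B^-$, we have $\eps(d)=O(d^k)$ for every $k$.

\begin{lemma}\label{lem:barrier}
For all small $d$, we have $\delta(d)\leq\eps(d)$.
\end{lemma}

\begin{proof}
Choose a basis of $\R^n$ whose elements $\omega$ are so close to $e_n$ that $\partial_{\xi_n}a(\omega)$ is positive definite, and are such that $a(\omega)$ has $\ell$ distinct eigenvalues. By (R1), the distinct eigenvalues of $a_1(z,\omega)$ are uniformly separated for $z$ near $0$. When $\omega$ is replaced by $\omega\pm\kappa\nabla\theta(z)$, with $\kappa>0$ small, the min-max principle shows that each eigenvalue moves by an amount comparable to $\kappa$. So there is $\kappa_0>0$ such that
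\begin{equation}\label{eq:gap}
\dist\bigl(\spec a_1(z,\omega),\ \spec a_1(z,\omega\pm\kappa\nabla\theta(z))\bigr)\geq\kappa/C,
\qquad0<\kappa\leq\kappa_0.
\end{equation}

Let $z$ stand for one of the variables $x,y$, and let $b$ be smooth with $0<b'\leq\kappa_0$. Suppose that
\[
\phi(x,y)=\pm\omega\cdot(x-y)-b(\theta(z))
\]
has a local maximum on $R$ near $(0,0)$. By Proposition~\ref{prop:normal}(iii), $a_2(x,d_x\phi)$ and $a_1(y,d_y\phi)$ share an eigenvalue there. These matrices differ by $O(|x-y|+\|a_1-a_2\|(z))$ from the two symmetric matrices in \eqref{eq:gap}, taken in some order, with $\kappa=b'(\theta(z))$. Writing $e=\delta+\eps$, we obtain, if $z_n\geq0$,
\begin{equation}\label{eq:touch}
b'(\theta(z))\leq C_1e(\theta(z)),
\end{equation}
with $C_1$ independent of $b$.

Since $e(d)=o(d)$, we can fix a small $d_0$ such that $C_1e(d_0)<\kappa_0$ and $|\omega|\delta(d_0)<\kappa_0d_0/2$ for each $\omega$. Let $d<d'<d_0/2$ and $C_1e(d')<\kappa\leq\kappa_0$. Choose a convex $b$ with
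\[
b(0)=0,\qquad b'=\kappa\ \text{ on }[0,d],\qquad b'=\kappa_0\ \text{ on }[d',d_0].
\]
Then $b'>C_1e$ on $[0,d_0]$, and $b(d_0)>|\omega|\delta(d_0)$.

Suppose that $\phi$ has a positive maximum on $\{(x,y)\in R:z\in X_{d_0}\}$. At the maximum point $x\neq y$, so $z_n>0$ by Lemma~\ref{lem:coarse}. Also $\theta(z)<d_0$. The point is therefore a local maximum on $R$, and this contradicts \eqref{eq:touch}.

Hence $|\omega\cdot(x-y)|\leq\kappa d$ whenever $(x,y)\in R$ and $z\in X_d$. Letting $\kappa\downarrow C_1e(d')$ and $d'\downarrow d$, we find $\delta(d)\leq Cd(\delta(d)+\eps(d))$. The lemma follows.
\end{proof}

\subsection{From the support to the symbols}

\begin{lemma}\label{lem:gain}
There is $C$ with the following property. If $d,\eta>0$ are small, $\delta(d)\leq\eta$, and $r=\eta^{1/10}\leq d/10$, then
\[
\eps(d-10r)\leq C\eta^{3/2}.
\]
\end{lemma}

\begin{proof}
Fix $x_0\in X_{d-10r}$. The ball $B(x_0,4r)$ lies in $X_d\cup B^-$. So $|x-y|\leq\eta$ whenever $(x,y)\in R$ and $x$ or $y$ is in this ball. All constants below are independent of $x_0$, $d$ and $\eta$.

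\emph{Step 1: approximation by a differential operator.} Let $L=I+\sum_km_k\partial_k$. By \eqref{eq:gauge}, $U$ and $L$ agree on affine functions. For $z\in B(x_0,2r)$, the support condition and the boundedness of $U$ give
\[
\|Uv\|_{L^2(B(z,\eta))}\leq C\|v\|_{L^2(B(z,2\eta))}.
\]
Taking $v=(y_k-z_k)I$, we obtain $\|m_k\|_{L^2(B(z,\eta))}\leq C\eta^{1+n/2}$. Next let $u\in C_0^\infty(B(x_0,r))$, and let $v$ be $u$ minus its first order Taylor polynomial at $z$. Then $(U-L)u=(U-L)v$, and so
\[
\|(U-L)u\|_{L^2(B(z,\eta))}\leq C\eta^{2+n/2}\|\nabla^2u\|_{L^\infty}.
\]
The support of $(U-L)u$ is covered by $O((r/\eta)^n)$ such balls. Therefore
\begin{equation}\label{eq:taylor}
\|(U-L)u\|_{L^2}\leq C\eta^2r^{n/2}\|\nabla^2u\|_{L^\infty}.
\end{equation}

\emph{Step 2: two small differential operators.} Let $L^t$ be the formal adjoint of $L$ for $(\cdot,\cdot)$, and put
\[
D_1=A_2L-LA_1,\qquad D_2=L^tQL-I.
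\]
These are fixed differential operators of order at most three, with smooth coefficients. Because $U$ is a unitary intertwining operator,
\begin{align*}
(D_1u,v)&=((L-U)u,A_2^tv)-((L-U)A_1u,v),\\
(D_2u,v)&=(Q(L-U)u,Lv)+(QUu,(L-U)v).
\end{align*}
Write $|u|_r=\sum_{|\gamma|\leq4}r^{|\gamma|}\|\partial^\gamma u\|_{L^\infty}$. Since $\eta^2r^{-4}=r^{16}$, \eqref{eq:taylor} gives
\begin{equation}\label{eq:weak}
|(D_ju,v)|\leq Cr^{n+16}|u|_r|v|_r,\qquad u,v\in C_0^\infty(B(x_0,r)).
\end{equation}

Let $D_j=\sum_{|\gamma|\leq3}b_\gamma\partial^\gamma$. Replacing each $b_\gamma$ by its Taylor polynomial of degree $18$ at $x_0$ preserves \eqref{eq:weak}. Now rescale $B(x_0,r)$ to the unit ball. The operators of order at most three with polynomial coefficients of degree at most $18$ form a finite dimensional space. On this space, the norm of the bilinear form with respect to the $C^4$ norms of test functions is equivalent to any other norm. It follows that $r^{|\nu|-|\gamma|}|\partial^\nu b_\gamma(x_0)|\leq Cr^{16}$ for $|\nu|\leq18$. In particular,
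\begin{equation}\label{eq:coeff}
|b_\gamma(x_0)|+|\nabla b_\gamma(x_0)|\leq Cr^{15}=C\eta^{3/2}.
\end{equation}

\emph{Step 3: use of the coupling condition.} Write $m(\xi)=\sum_km_k\xi_k$. Up to sign, the third order coefficients of $D_1$ are those of the polynomial
\[
a_2(x,\xi)m(\xi)-m(\xi)a_1(x,\xi).
\]
The coefficient of $\partial_l$ in $D_2$ is
\[
Qm_l-m_l^TQ-\sum_k\bigl[\partial_k(m_k^TQ)\bigr]m_l-\sum_km_k^T\bigl[Q\partial_km_l\bigr].
\]
Regard the expressions in square brackets as given smooth coefficients; they vanish at $0$. The two displayed quantities, together with $\tr m_k=0$, can then be written as $\mathcal L(x)m(x)$, where $\mathcal L(x)$ is a linear map on $n$-tuples of matrices that depends smoothly on $x$.

An element of the kernel of $\mathcal L(0)$ is symmetric, has zero trace, and commutes with $a(\xi)$. By (R2) it is zero. So $\mathcal L$ has a smooth left inverse near $0$, and \eqref{eq:coeff} gives
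\[
|m(x_0)|+|\nabla m(x_0)|\leq C\eta^{3/2}.
\]
Finally, the second order coefficients of $D_1$ are those of $a_1-a_2$, up to $O(|m|+|\nabla m|)$. Another use of \eqref{eq:coeff} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Take $d_0>0$ small, so that in particular $\eps(d_0)\leq d_0^{20}$. Set
\[
\eta_k=2^{-k}d_0^{20},\qquad d_{k+1}=d_k-10\eta_k^{1/10}.
\]
Then $d_k\geq d_0-Cd_0^2\geq d_0/2$ for all $k$. If $\eps(d_k)\leq\eta_k$, then Lemma~\ref{lem:barrier} gives $\delta(d_k)\leq\eta_k$, and Lemma~\ref{lem:gain} gives
\[
\eps(d_{k+1})\leq C\eta_k^{3/2}\leq\eta_{k+1}.
\]
By induction, $\delta(d_0/2)=0$.

The proof of \eqref{eq:taylor} now applies with $x_0=0$, a fixed small $r$, and arbitrarily small $\eta$. It gives $m_k=0$ and $Uu=Lu=u$ for $u$ supported near $0$. In the original coordinates and frames, this says that $U$ is local near $p$.
\end{proof}

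\section{Proofs of the theorems}\label{sec:proofs}

We will use the following elementary fact. If $D$ is a nonempty proper open subset of a connected manifold, then there is a ball $B\subset D$, relatively compact in a chart, whose boundary contains a point $p\notin D$. In suitable coordinates centred at $p$, the ball is given near $p$ by $y_n<0$.

\subsection{Recovery of the manifold and the system}

\begin{proof}[Proof of Theorem~\ref{thm:system}]
Let $U$ be given by Lemma~\ref{lem:unitary}. Wherever $U$ is local, the pair $(\Phi,G)$ is determined by $U$. Disjoint open sets have disjoint images under $\Phi$, because $U$ preserves orthogonality. Hence there is a largest open set $D\supset O$ on which $U$ is local.

Suppose that $D\neq M_1$, and choose $B$ and $p$ as above. As the manifolds are closed, $U$ is a bijection between the spaces of smooth sections. Take a smooth section $v$ with $v(p)\neq0$. For $\chi\in C^\infty(M_2)$, \eqref{eq:local} gives
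\[
U^{-1}(\chi Uv)=(\chi\circ\Phi)v\quad\text{on }D.
\]
So $\chi\circ\Phi$ extends smoothly to a neighbourhood of $p$. It follows that $\Phi$ has a limit $q$ at $p$ and extends smoothly near $p$. In the same way, $\Phi^{-1}$ extends smoothly near $q$, and so $d\Phi(p)$ is invertible. Applying \eqref{eq:local} to sections that form a frame at $p$, we see that $G$ extends smoothly. So does $G^{-1}$, by symmetry.

Use the extensions of $\Phi$ and $G$ to transport the coordinates and a frame from $p$ to $q$. Proposition~\ref{prop:local} then applies and gives $p\in D$, a contradiction. Thus $D=M_1$. The set $\Phi(M_1)$ is open and compact, so it equals $M_2$.
\end{proof}

\subsection{Recovery of the elastic medium}

We prove here the uniqueness assertion of Theorem~\ref{thm:elastic}, for the set $\mathcal A$ defined in the introduction.

By Duhamel's formula, $\Lambda^{O,T}_{\rho,c}$ determines $\cos(t\sqrt A)(\rho^{-1}f)$ on $O$, for $f\in C_0^\infty(O)$ and $0\leq t<T$. Taking $t=0$ gives $\rho_1=\rho_2$ on $O$, and then \eqref{eq:data} follows. Let $U$ be given by Lemma~\ref{lem:unitary}.

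The kernel of each $A_j$ consists of the infinitesimal rigid motions $v(y)=b_0+b_1\times y$. For such a $v$, the field $Uv$ is again an infinitesimal rigid motion, and it equals $v$ on $O$. Hence $Uv=v$. Wherever $U$ is local, \eqref{eq:local} with $b_1=0$ now gives $G=I$. With general $b_1$, it then gives $\Phi(y)=y$.

Let $D$ be the largest open set such that $Uf=f$ for $f\in C_0^\infty(D)$. Let $\Omega_0$ be a connected dense open set of regular points of $A_1$. It meets $O\subset D$. If $\Omega_0\not\subset D$, there are a ball $B\subset D$ and a point $p\in\partial B\cap\Omega_0$ outside $D$. By Proposition~\ref{prop:local}, $U$ is local near $p$. The preceding paragraph then gives $p\in D$, a contradiction.

So $D$ is dense. On $D$, unitarity gives $\rho_1=\rho_2$, and the intertwining relation gives $a_1=a_2$. The latter means that $(c_1-c_2)_{ijkl}$ is antisymmetric in $(j,l)$. It is also symmetric in $(i,j)$, and so it vanishes. By continuity, the two media coincide in $\Omega$.

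\subsection{Isotropic and generic media}

The next two lemmas complete the proof of Theorem~\ref{thm:elastic}. Both use the following observation. If $m(\xi)$ is a symmetric matrix and $\alpha(\xi)$ is a scalar, both linear in $\xi$, then
\begin{equation}\label{eq:braid}
m(\xi)\xi=\alpha(\xi)\xi\ \text{ for all }\xi
\quad\Longrightarrow\quad m=\alpha I.
\end{equation}
Indeed, $(m(\xi)-\alpha(\xi)I)u\cdot v$ is then antisymmetric in $(\xi,u)$ and symmetric in $(u,v)$.

\begin{lemma}\label{lem:iso}
On a Riemannian manifold, the operator of isotropic elasticity with smooth coefficients $\rho>0$, $\mu>0$, $\lambda>-2\mu/n$ satisfies \textup{(H)}, and every point is regular.
\end{lemma}

\begin{proof}
The symbol is $\rho^{-1}(\mu|\xi|^2I+(\lambda+\mu)\xi\otimes\xi)$, with $\lambda+\mu>0$. So (R1) holds with $\ell=2$. If $m(\xi)$ commutes with the symbol, then $m(\xi)\xi$ is parallel to $\xi$. The factor of proportionality is linear in $\xi$ because $n\geq2$, and \eqref{eq:braid} gives (R2).

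Property (H) is known, and we recall why. Suppose that finitely many functions $u_i$ satisfy
\[
\partial_t^2u_i-\Delta_{g_i}u_i=\sum_kB_{ik}u_k,
\]
where the metrics $g_i$ and the first order differential operators $B_{ik}$ are smooth and independent of $t$. Then unique continuation holds across every smooth hypersurface that is noncharacteristic for all the operators $\partial_t^2-\Delta_{g_i}$. This is the extension of Tataru's theorem to principally diagonal systems; see \cite{EINT} and \cite{dHLLO}.

View the displacement $u$ as a one-form, and put $v=d^*u$ and $w=du$. The elastic equation reads
\[
\partial_t^2u+\frac{\lambda+2\mu}{\rho}\,dv+\frac\mu\rho\,d^*w
=\frac2\rho\,d\bigl(u(\nabla\mu)\bigr)+B(u,v,w),
\]
with $B$ of order zero. Apply $d^*$ and $d$, and use $(dd^*+d^*d)u=dv+d^*w$. This gives a principally diagonal system for $(u,v,w)$, whose squared speeds are $\mu/\rho$ and $(\lambda+2\mu)/\rho$. Hence (H) holds.
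\end{proof}

\begin{lemma}
The set $\mathcal A$ is residual in $\mathcal M$.
\end{lemma}

\begin{proof}
\emph{The Holmgren property.} Let $B$ be a ball with rational centre and radius, with $\overline B\subset\R\times\Omega$. Let $B'$ be the concentric ball of half the radius. Given a polynomial $\phi$ with rational coefficients and an integer $k\geq1$, let $\mathcal N_{B,\phi,k}$ be the set of media with the following two properties. First,
\[
|\det((\partial_t\phi)^2I-a(x,d_x\phi))|\geq1/k\quad\text{on }\overline B.
\]
Second, there is a solution of $(\partial_t^2+A)u=0$ in $B$ with
\[
\|u\|_{H^5(B)}\leq k,\qquad\|u\|_{L^2(B\cap\{\phi>0\})}\geq1,
\qquad u=0\ \text{ on }(B\setminus B')\cap\{\phi>0\}.
\]
This set is closed, by Rellich's theorem. For $u$ as above, $u\in C^2$, and $\phi$ attains its maximum on $\supp u$ at a noncharacteristic point of $\overline{B'}$. By Holmgren's theorem for systems \cite[Chapter~3]{Jo}, $\mathcal N_{B,\phi,k}$ contains no medium with polynomial coefficients. It is therefore nowhere dense.

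Suppose that (H) fails for a medium, at a point $z_0$. Subtracting $|z-z_0|^2$, we may assume that the local maximum is strict. Choose a small $B$ with $z_0\in B'$. After adding a constant, approximate the test function in $C^1$ by a rational polynomial that is positive at $z_0$ and negative on $\supp u\cap(\overline B\setminus B')$. A multiple of $u$ then shows that the medium lies in some $\mathcal N_{B,\phi,k}$. Thus (H) holds on a residual set.

\emph{Regular points.} Consider the space $\C^{21}$ of complex tensors with the elastic symmetries, and their symbols $a(\xi)_{ik}=\sum c_{ijkl}\xi_j\xi_l$. Let $\mathcal D$ be the set of tensors with at least one of these properties:
\begin{itemize}
\item[(a)] $a(\xi)$ has an eigenspace of dimension at least two for infinitely many $[\xi]\in\C P^2$;
\item[(b)] $a(\xi)$ commutes for all $\xi$ with a nonzero, trace-free, complex symmetric $m(\xi)$ that is linear in $\xi$.
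\end{itemize}
Then $\mathcal D$ is a closed algebraic cone, because projections along projective spaces are closed and have upper semicontinuous fibre dimension. A positive real tensor outside $\mathcal D$ satisfies (R1), with $\ell=3$, and (R2). We show that $\mathcal D$ has codimension at least two.

Let $J$ be a complex symmetric matrix whose eigenspaces all have dimension one, and let $c_{ijkl}=\delta_{ij}J_{kl}+J_{ij}\delta_{kl}$. With $\zeta=J\xi$, its symbol is
\[
a(\xi)=\xi\otimes\zeta+\zeta\otimes\xi.
\]
Outside finitely many lines, $\xi$ and $\zeta$ are independent, and then $a(\xi)$ has rank two. The quadratic form $\xi\cdot\xi$ is irreducible. It does not divide $\zeta\cdot\zeta$, since $J^2$ is not scalar.

If $\xi$ and $\zeta$ are independent, an eigenspace of dimension two must be their span. This forces $\xi\cdot\xi=\zeta\cdot\zeta=0$, which has finitely many solutions in $\C P^2$. So (a) fails.

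If a symmetric $m(\xi)$ commutes with $a(\xi)$, then $m\xi\wedge\zeta+m\zeta\wedge\xi=0$. By Cartan's lemma,
\[
m\xi=\alpha\xi+\beta\zeta,\qquad m\zeta=\gamma\xi+\alpha\zeta.
\]
The coefficients are homogeneous of degree one and holomorphic outside finitely many lines, so they are linear by Hartogs' theorem. The symmetry of $m$ gives $\beta\,\zeta\cdot\zeta=\gamma\,\xi\cdot\xi$, and hence $\beta=0$. By \eqref{eq:braid}, $m$ is scalar. So (b) fails too.

The symmetric matrices that we excluded are those of the form $J=sI+v\otimes v$. They form a cone of dimension four in $\C^6$, so some two-dimensional subspace meets this cone only at $0$. The corresponding two-dimensional subspace of $\C^{21}$ meets $\mathcal D$ only at $0$. This proves the bound on the codimension.

The real points of $\mathcal D$ thus form a closed set that is a finite union of submanifolds of codimension at least two in $\R^{21}$. By Thom's transversality theorem, for a residual set of media the set $\{x\in\Omega:c(x)\in\mathcal D\}$ is a finite union of submanifolds of dimension at most one. Its complement in $\Omega$ is open, dense and connected, and consists of regular points.
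\end{proof}

\subsection{From fractional data to wave data}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
We follow \cite{FKU}, and include the argument to make clear that it does not depend on the system being scalar. For smooth sections $u_j$ of $E_j$, write $u_1\sim u_2$ if they agree on $O$. The comparison principle states that
\begin{equation}\label{eq:compare}
u_1\sim u_2\ \text{ and }\ A_1^\alpha u_1\sim A_2^\alpha u_2
\quad\Longleftrightarrow\quad
e^{-tA_1}u_1\sim e^{-tA_2}u_2\ \text{ for all }t\geq0.
\end{equation}
The implication from right to left follows from the formula
\[
A^\alpha u=\frac1{\Gamma(-\alpha)}\int_0^\infty(e^{-tA}u-u)\,t^{-1-\alpha}\,dt.
\]

For the converse, fix $x\in O$ and let $H(t)=(e^{-tA_1}u_1-e^{-tA_2}u_2)(x)$. Each derivative of $H$ is bounded. By Lemma~\ref{lem:cones}(i), $\cC_1(s)u_1=\cC_2(s)u_2$ near $x$ for small $|s|$. Since
\[
e^{-tA_j}=(4\pi t)^{-1/2}\int_\R e^{-s^2/4t}\,\cC_j(s)\,ds,
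\]
$H$ and its derivatives are $O(e^{-c/t})$ as $t\downarrow0$, for some $c>0$. By locality, $A_1^\alpha A_1^ku_1\sim A_2^\alpha A_2^ku_2$ for all $k\geq0$. Hence $\int_0^\infty H^{(k)}(t)t^{-1-\alpha}dt=0$. Integrating by parts, we see that all moments of $s^{\alpha-1}H(1/s)$ on $(0,\infty)$ vanish. This function is integrable and decays exponentially, so $H=0$. This proves \eqref{eq:compare}.

Let $f\in C_0^\infty(O)$ and $u_j=P_j^{-1}f$. These sections are smooth and satisfy the left side of \eqref{eq:compare}. Taking Laplace transforms gives $(A_1+z)^{-1}P_1^{-1}f\sim(A_2+z)^{-1}P_2^{-1}f$ for $z>0$. By taking adjoints, the sections $w_j=P_j^{-1}(A_j+z)^{-1}f$ satisfy $w_1\sim w_2$. Since
\[
A_j^\alpha(A_j+z)w_j=f-(A_j+z)(V_jw_j),
\]
we may apply \eqref{eq:compare} to $(A_j+z)w_j$. It shows that $e^{-tA_1}w_1-e^{-tA_2}w_2$ is annihilated on $O$ by $z-\partial_t$. This difference vanishes at $t=0$, and hence for all $t$. By \eqref{eq:compare} once more, $P_1w_1\sim P_2w_2$. In other words,
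\[
(A_1+z)^{-1}f\sim(A_2+z)^{-1}f,\qquad z>0.
\]
The spectral measures of $A_1$ and $A_2$ therefore agree when tested against sections in $C_0^\infty(O)$. So \eqref{eq:data} holds for every $T$, and Theorem~\ref{thm:system} provides $U$.

It remains to recover the potential. Note that $v=0$ whenever $e^{-tA_2}v=0$ on $O$ for all $t$. Indeed, by the spectral theorem, such a $v$ is orthogonal to the dense subspace found in the proof of Lemma~\ref{lem:unitary}. Applying this to $v=Uu_1-u_2$ gives $Uu_1=u_2$.

The symmetric bundle endomorphism $Y=UV_1U^{-1}-V_2$ therefore satisfies $YP_2^{-1}f=0$ for all $f\in C_0^\infty(O)$. It also vanishes over $O$. Let $\varphi$ be any smooth section of $E_2$, and put $v=P_2^{-1}Y\varphi$. By duality $v=0$ on $O$, and then $A_2^\alpha v=Y\varphi-V_2v=0$ on $O$. Applying \eqref{eq:compare} to the pair $(0,v)$, we conclude that $v=0$. Hence $Y=0$.
\end{proof}

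\end{document}
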